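\documentclass[a4paper]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{geometry,enumerate}
\usepackage{hyperref}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cEnd}{\mathcal{E}\mathit{nd}}
\newcommand{\Db}{\mathrm{D}^b}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}

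\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{question}{Question $\star$}

\numberwithin{equation}{section}

\title{On the derived categories of non-projective symplectic resolutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that all crepant resolutions of a conical symplectic variety, projective or not, carry tilting bundles with one and the same endomorphism algebra. In particular they are all derived equivalent. This removes the projectivity hypothesis from a theorem of Kaledin \cite{Kal08}, and it proves the Bondal--Orlov conjecture, in the form stated by Van den Bergh \cite{VdB22}, for resolutions of conical symplectic varieties by schemes.

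The result applies to the non-projective resolutions of hypertoric varieties, hyperpolygon cones and quiver varieties found by Arbo--Proudfoot, Hubbard and Kaplan--Schedler.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

In this paper we compare the derived categories of the crepant resolutions of a symplectic cone, without assuming that these resolutions are projective. Bondal--Orlov \cite[Conjecture~4.4]{BO02} and Kawamata \cite[Conjecture~1.2]{Kaw02} predicted that any two crepant resolutions of a Gorenstein variety are derived equivalent, and Van den Bergh \cite[Conjecture~1.2]{VdB22} states this prediction with the projectivity hypotheses explicitly removed. For symplectic singularities, Kaplan and Schedler \cite[Section~1.1]{KS25} ask in what sense different proper crepant resolutions are equivalent. We consider the following common case of the two problems.

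\begin{question}
Are any two proper crepant resolutions of a conical symplectic variety derived equivalent?
\end{question}

We show that the answer is yes, in every dimension.

\vspace{0.5cm}

Let $Y=\Spec R$ be a conical symplectic variety over $\CC$ (Definition~\ref{conedef}), for instance a symplectic quotient singularity, the normalisation of a nilpotent orbit closure, or an affine Nakajima quiver variety. By a \emph{crepant resolution} of $Y$ we mean a proper birational morphism $\pi\colon X\to Y$ from a smooth variety, such that $K_X=\pi^*K_Y$.

The projective crepant resolutions of $Y$ are well understood. They are classified by the chambers of a hyperplane arrangement \cite{Nam15}. Using quantisation in positive characteristic, Bezrukavnikov--Kaledin \cite{BK04} (for quotient singularities) and Kaledin \cite{Kal08} (in general) proved that they carry tilting bundles and are derived equivalent to one another.

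Non-projective crepant resolutions of symplectic cones were first found by Arbo and Proudfoot \cite{AP16}, among hypertoric varieties. Hubbard \cite{Hub24} classified them for hyperpolygon cones. Kaplan and Schedler \cite{KS25} constructed many more, and gave evidence that most crepant resolutions of large quiver varieties are not projective. Kaledin's theorem does not apply to any of these. Derived equivalences without projectivity are known in some other settings: see \cite{Log08} and \cite[Appendix~C]{SVdB20} for a toric threefold, and \cite[Corollary~B]{FPV26} for fine compactified universal Jacobians.

\vspace{0.5cm}

Our main result answers Question~$\star$.

\begin{maintheorem}\label{thmA}
Let $Y=\Spec R$ be a conical symplectic variety which has a crepant resolution. There is an $R$-algebra $\Lambda$ such that every crepant resolution $X$ of $Y$, projective or not, carries a tilting bundle $\cE_X$ with $\End(\cE_X)=\Lambda$.

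In particular, for any two crepant resolutions $X$ and $X'$ there is a $Y$-linear equivalence
\[
\Db(X)\simeq\Db(X').
\]
Its kernel is a Cohen--Macaulay sheaf on $X\times_YX'$.
\end{maintheorem}

We deduce Theorem~\ref{thmA} from Kaledin's construction, in the form recalled in Theorem~\ref{kaledin}, and from the following statement, whose proof does not use quantisation. Recall that all crepant resolutions of $Y$ are isomorphic in codimension one, so a reflexive sheaf on one of them determines a reflexive sheaf on each of the others.

\begin{maintheorem}\label{thmB}
Let $Y$ be a conical symplectic variety which has a crepant resolution. A reflexive sheaf which is a tilting bundle on every projective crepant resolution of $Y$ is a tilting bundle on every crepant resolution of $Y$.
\end{maintheorem}

The hypothesis is not vacuous, because $Y$ then has a projective crepant resolution (Corollary~\ref{smoothcor}).

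\vspace{0.5cm}

The proof does not connect $X$ to a projective resolution by flops. We observe instead that $X$ is glued from open subsets of the projective resolutions $X_1,\dots,X_r$ (Proposition~\ref{chartsprop}). So each point $x\in X$ defines a $\Lambda$-module $M_x$, and the task is to prove that $M_x$ and $M_y$ are orthogonal when $x\neq y$ come from different charts $X_i$ and $X_j$. For this it is not enough that $(x,y)$ lies off the graph of $X_i\dashrightarrow X_j$ (Example~\ref{mukaiex}).

We deform all the $X_i$ over a line in such a way that they become isomorphic, and we let $W\subset X_1\times\dots\times X_r$ be the limit of the graph of these isomorphisms. Two facts then finish the argument. First, every point of $W$ has exactly one point of $X$ among its coordinates (Proposition~\ref{coverprop}). Second, if $M_x$ and $M_y$ are not orthogonal, then $x$ and $y$ are coordinates of one point of $W$ (Proposition~\ref{supportprop}). Limits of graphs were used by Huybrechts \cite{Huy99} to compare birational hyperk\"ahler manifolds, and by Bezrukavnikov--Riche \cite{BR12} to construct kernels on Springer resolutions.

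Throughout the paper the resolutions are schemes and the base is a cone. We do not treat resolutions by algebraic spaces or stacks, nor non-conical bases, which are also part of \cite[Conjecture~1.2]{VdB22}.

\section{Crepant models of a symplectic cone}

\subsection{Models}
We work over $\CC$. A variety is an integral separated scheme of finite type. Our terminology for singularities and for the minimal model program is that of \cite{KM98}.

\begin{definition}\label{conedef}
A \emph{conical symplectic variety} is a normal affine variety $Y=\Spec R$, where $R=\bigoplus_{k\geq0}R_k$ and $R_0=\CC$, together with a symplectic form on its smooth locus which is homogeneous of positive degree and extends to a regular $2$-form on a resolution of $Y$.
\end{definition}

We fix such a variety $Y$, of dimension $n$. It has canonical Gorenstein singularities \cite[Proposition~1.3]{Bea00}, and the top power of the symplectic form trivialises $K_Y$. Every crepant resolution of $Y$ is symplectic.

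A \emph{model} of a variety is a normal variety with a proper birational morphism to it. A point of a model is determined by its local ring, which is a subring of the function field, so we regard models as sets of local rings. Thus, for two models $V$ and $V'$, the intersection $V\cap V'$ is the largest open subset on which $V\dashrightarrow V'$ is an isomorphism. A model is \emph{small} if it has no exceptional divisors.

A \emph{terminalisation} of $Y$ is a projective crepant model with $\QQ$-factorial terminal singularities. There is at least one terminalisation, and there are finitely many \cite{BCHM10,Nam15}. We denote them by
\[
X_1,\dots,X_r .
\]

\begin{lemma}\label{modelslemma}
Let $V$ and $V'$ be crepant models of $Y$, with $V'$ terminal.
\begin{enumerate}[(1)]
\item Every point of codimension at most one of $V$ lies in $V'$.
\item If $V$ is projective, $V'$ is a terminalisation and $V\dashrightarrow V'$ is a morphism, then $V=V'$.
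\item If $V$ and $V'$ are smooth, then they coincide over the complement of a closed subset of $Y$ of codimension at least three.
\end{enumerate}
\end{lemma}

\begin{proof}
A prime divisor of $V$ has discrepancy zero over $Y$, hence over $V'$. So it is not exceptional over $V'$, which proves (1). Part (2) follows from (1), because the exceptional locus of a projective birational morphism onto a $\QQ$-factorial variety has pure codimension one. For (3), the images of $V\setminus V'$ and $V'\setminus V$ in $Y$ are closed. They contain no point $y$ of codimension at most two, since over $\Spec\cO_{Y,y}$ both models are the minimal resolution.
\end{proof}

\subsection{Projective charts}
Descriptions of non-projective varieties by charts of projective ones are familiar from the theory of Cox rings \cite{ADHL15,Hub24}. The version that we need follows directly from the minimal model program.

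\begin{proposition}\label{chartsprop}
Every crepant resolution $X$ of $Y$ is the union of its open subsets $X\cap X_1,\dots,X\cap X_r$.
\end{proposition}

\begin{proof}
Let $U\subset X$ be an affine open subset, and choose a smooth projective model $V$ of $Y$ containing $U$. The divisor $E$ of the volume form of $Y$ on $V$ is a canonical divisor. It is effective, exceptional over $Y$ and disjoint from $U$.

Run a minimal model program with scaling for $V$ over $Y$. It terminates by \cite[Corollary~1.4.2]{BCHM10}. At each step the contracted curves are negative on the transform of $E$, so they lie in its support. Therefore $U$ remains an open subset of every model in the sequence. On the last model the transform of $E$ is effective, exceptional and nef over $Y$, so it is zero by the negativity lemma. Hence the last model is a terminalisation containing $U$.
\end{proof}

\section{A common deformation of the projective models}

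\subsection{Lifting the terminalisations}
We denote by $t$ the coordinate on $\Aff^1$. We use the following result.

\begin{theorem}[Namikawa \cite{Nam08,Nam11,Nam15}]\label{namikawa}
Let $X_1$ be any terminalisation of $Y$. There are morphisms $\cX_1\to\cY\to\Aff^1$ of schemes of finite type with the following properties.
\begin{enumerate}[(1)]
\item The scheme $\cY$ is affine, $\cX_1\to\cY$ is projective, both schemes are flat over $\Aff^1$, and the fibre over $t=0$ is $X_1\to Y$.
\item The morphism $\cX_1\to\cY$ is an isomorphism over $\cY\setminus Y$.
\item Every line bundle on $X_1$ has a positive power which extends to $\cX_1$.
\item The deformation $\cX_1$ is locally trivial: $\widehat{\cO}_{\cX_1,x}\cong\widehat{\cO}_{X_1,x}[[t]]$ for every closed point $x\in X_1$.
\end{enumerate}
\end{theorem}

Here $\cX_1$ is the restriction of the universal $\Gm$-equivariant Poisson deformation of $X_1$ to a general line through the origin, and $\cY$ is its affinisation. Property (3) holds because a power of the line bundle is $\Gm$-linearisable, $H^2(X_1,\cO_{X_1})=0$, and the action is contracting.

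We will not need the $\Gm$-action on $\cY$ again, so we may shrink $\cY$ to an affine open neighbourhood of $Y$. By inversion of adjunction \cite[Theorem~5.50]{KM98}, we can then assume that $\cY$ is a normal Gorenstein variety and that the pair $(\cY,Y)$ is plt. By (1) and (2), $\cX_1$ is a small model of $\cY$. The \emph{central fibre} of a model of $\cY$ is its subscheme $t=0$.

\begin{lemma}\label{fibrelemma}
The central fibre $V$ of a small projective model $\cV$ of $\cY$ is a projective crepant model of $Y$.
\end{lemma}

\begin{proof}
Since $\cV$ is small, the Cartier divisor $V$ is the strict transform of $Y$, and $K_\cV+V$ is the pullback of $K_\cY+Y$. So $(\cV,V)$ is plt, and $V$ is normal by \cite[Proposition~5.51]{KM98}. It is crepant over $Y$ by adjunction.
\end{proof}

Flops of terminalisations lift to their Poisson deformations \cite{Nam08,Nam15}. We need this in the following pointwise form; for smooth $X_i$, compare \cite[Section~2.1]{Los21}. Step~2 of the proof is a minimal model program in a family, as in \cite{dFH11}.

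\begin{proposition}\label{liftprop}
After shrinking $\cY$, there are small projective $\QQ$-factorial models $\cX_1,\dots,\cX_r$ of $\cY$, which are isomorphic to $\cY$ over $\cY\setminus Y$ and have central fibres $X_1,\dots,X_r$, such that
\begin{equation}\label{compat}
\cO_{\cX_i,x}=\cO_{\cX_j,x}\qquad\text{for all }x\in X_i\cap X_j.
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: we may assume that $\cX_1$ is $\QQ$-factorial.} Let $\cV\to\cX_1$ be a small $\QQ$-factorialisation \cite[Corollary~1.4.3]{BCHM10}. By Lemmas~\ref{fibrelemma} and~\ref{modelslemma}(2), it is an isomorphism on central fibres. So it is finite, hence an isomorphism, over a neighbourhood of $Y$. We shrink $\cY$ accordingly.

\emph{Step 2: construction of $\cX_i$.} Let $L$ be an ample line bundle on $X_i$. After replacing $L$ by a power, its strict transform on $X_1$ is a line bundle which extends to a line bundle $\cL$ on $\cX_1$. Let $\cD$ be the divisor of a nonzero section of $\cL$. For small rational $\epsilon>0$ the pair $(\cX_1,\epsilon\cD)$ is klt, and $K_{\cX_1}$ is pulled back from $\cY$. By \cite[Corollary~1.4.2]{BCHM10}, a minimal model program with scaling for this pair over $\cY$ is a finite sequence of flips
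\[
\cX_1=\cV_0\dashrightarrow\cV_1\dashrightarrow\dots\dashrightarrow\cV_s .
\]
Let $V_k$ be the central fibre of $\cV_k$, and let $\cL_k$ be the $\QQ$-line bundle on $\cV_k$ induced by $\cL$. By the base point free theorem, $\cL_s$ is semiample.

We claim that $\cV_k$ is isomorphic to $\cY$ over $\cY\setminus Y$, and that $\cX_1\dashrightarrow\cV_k$ is an isomorphism at every point of codimension at most one of $X_1$. This is clear for $k=0$; suppose that it holds for $k$. By Lemmas~\ref{fibrelemma} and~\ref{modelslemma}(1), the varieties $V_k$, $X_1$ and $X_i$ are then isomorphic in codimension one, and $\cL_k|_{V_k}$ is the strict transform of $L$. So the stable base locus of $\cL_k|_{V_k}$ has codimension at least two in $V_k$. The next flipping locus is covered by curves which are contracted in $\cY$ and are negative on $\cL_k$. Such curves lie in $V_k$, and hence in that base locus. This proves the claim for $k+1$.

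On $V_s$ the strict transform of $L$ is semiample, so $V_s\dashrightarrow X_i$ is a morphism. By Lemma~\ref{modelslemma}(2), $V_s=X_i$. We set $\cX_i=\cV_s$. By the claim, \eqref{compat} holds whenever $x$ has codimension at most one in $X_i$.

\emph{Step 3: proof of \eqref{compat}.} Let $x\in X_i\cap X_j$. Choose an effective ample divisor $\cD_j$ on $\cX_j$ which does not contain $x$, and let $\cD_i$ be its strict transform on $\cX_i$. Since $\cD_i$ is $\QQ$-Cartier and does not contain $X_i$, the intersection $\cD_i\cap X_i$ has pure codimension one in $X_i$.

Suppose that $x\in\cD_i$. Then $x$ is a specialisation of a point $\xi\in\cD_i$ of codimension one in $X_i$. By Step~2, $\xi\in\cD_j$. The open set $X_i\cap X_j$ contains $x$, so $x$ is a specialisation of $\xi$ in $X_j$ as well. Hence $x\in\cD_j$, a contradiction.

The varieties $\cX_i\setminus\cD_i$ and $\cX_j\setminus\cD_j$ are normal and isomorphic in codimension one, and the second is affine. So the birational map from the first to the second is a morphism. It restricts to $X_i\dashrightarrow X_j$ on central fibres, so it sends $x$ to $x$. Therefore $\cO_{\cX_j,x}\subset\cO_{\cX_i,x}$, and equality follows by symmetry.
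\end{proof}

\subsection{The limit of the graph}

\begin{definition}
Let $\cW\subset\cX_1\times_\cY\dots\times_\cY\cX_r$ be the closure of $\cY\setminus Y$, with projections $p_i\colon\cW\to\cX_i$. We denote by $W$ the central fibre of $\cW$, with its reduced structure. We denote by $\cZ_{ij}=(p_i,p_j)(\cW)$ the closure of $\cY\setminus Y$ in $\cX_i\times_\cY\cX_j$.
\end{definition}

The scheme $W$ is reducible in general. It is connected: the morphism $\cW\to\cY$ is projective and birational and $\cY$ is normal, so $W\to Y$ is proper and surjective with connected fibres. Moreover, $p_i$ and $p_j$ agree on $p_i^{-1}(\cX_i\cap\cX_j)$, because they agree generically. By \eqref{compat} we obtain, for all $w\in W$,
\begin{equation}\label{coords}
p_i(w)\in X_i\cap X_j\quad\Longrightarrow\quad p_j(w)=p_i(w).
\end{equation}

The following proposition is the main geometric step.

\begin{proposition}\label{coverprop}
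Let $X$ be a crepant resolution of $Y$. For every closed point $w\in W$, the set $\{p_1(w),\dots,p_r(w)\}$ contains exactly one point of $X$.
\end{proposition}

\begin{proof}
We describe subsets by their closed points. Set
\[
W'=\{(w,x)\in W\times_YX:\ x=p_j(w)\text{ for some }j\},
\]
and let $q\colon W'\to W$ be the projection. We must show that $q$ is bijective.

Put $U_i=X\cap X_i$. If $(w,x)\in W'$ and $x\in U_i$, then $x=p_j(w)\in X_i\cap X_j$ for some $j$, so $x=p_i(w)$ by \eqref{coords}. Hence $W'\cap(W\times_YU_i)$ is the intersection of the graph of $p_i\colon W\to X_i$ with the open set $W\times_YU_i$. It is closed in $W\times_YU_i$, and $q$ maps it isomorphically onto the open subset $p_i^{-1}(U_i)$ of $W$.

The sets $U_i$ cover $X$ by Proposition~\ref{chartsprop}. So $W'$ is closed in $W\times_YX$ and, with the reduced structure on $W'$, the morphism $q$ is a local isomorphism. Since $X$ is proper over $Y$, the morphism $q$ is also proper. It is therefore finite \'etale, and its degree is constant because $W$ is connected. Over a general point of $Y$, each of $W$, $X$ and $W'$ has a single point. So the degree is one.
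\end{proof}

\begin{corollary}\label{sepcor}
Let $X$ be a crepant resolution of $Y$, and let $x\in X\cap X_i$ and $y\in X\cap X_j$ be distinct closed points of $X$. Then $(x,y)\notin\cZ_{ij}$.
\end{corollary}

\begin{proof}
Otherwise $x=p_i(w)$ and $y=p_j(w)$ for some closed point $w\in W$.
\end{proof}

\begin{corollary}\label{smoothcor}
If $Y$ has a crepant resolution, then all the terminalisations $X_1,\dots,X_r$ are smooth.
\end{corollary}

\begin{proof}
A smooth point of $X_i$ is a smooth point of $\cX_i$. By Proposition~\ref{coverprop}, the closed subset $\bigcap_ip_i^{-1}(\Sing\cX_i)$ of $\cW$ does not meet $W$. Its image in $\cY$ is closed, is disjoint from $Y$, and contains $\Sing(\cY\setminus Y)$. Hence the closure of $\Sing(\cX_1\setminus X_1)$ does not meet $X_1$. By Theorem~\ref{namikawa}(4), every singular point of $X_1$ would lie in this closure. So $X_1$ is smooth, and it was an arbitrary terminalisation.
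\end{proof}

\section{Tilting bundles}

From now on we assume that $Y$ has a crepant resolution. By Corollary~\ref{smoothcor}, the varieties $X_1,\dots,X_r$ are exactly the projective crepant resolutions of $Y$.

\subsection{Tilting bundles on the projective resolutions}
For a noetherian ring $\Lambda$, we denote by $\Db(\Lambda)$ the bounded derived category of finitely generated right modules. A vector bundle $\cE$ on a crepant resolution $X$ is a \emph{tilting bundle} if $\Ext^{k}(\cE,\cE)=0$ for $k>0$, the algebra $\End(\cE)$ has finite global dimension, and $\RHom(\cE,-)\colon\Db(X)\to\Db(\End(\cE))$ is an equivalence. For projective $X$ the last condition follows from the first two \cite[Proposition~2.2]{BK04}.

Let $X^\circ=X_1\cap\dots\cap X_r$. Its complement in each $X_i$ has codimension at least two.

\begin{definition}
A \emph{common tilting bundle} is a vector bundle $\cE$ on $X^\circ$ whose direct image $\cE_i$ on $X_i$ is a tilting bundle, for every $i=1,\dots,r$.
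\end{definition}

\begin{theorem}[Kaledin]\label{kaledin}
The projective crepant resolutions of a conical symplectic variety have a common tilting bundle.
\end{theorem}

\begin{remark}
This is the content of \cite[Theorems~1.4 and~1.8]{Kal08} together with the proof of \cite[Theorem~1.6]{Kal08}; see also \cite[Section~4]{Kal09} and \cite[Section~2.7]{Los21}. The statement of Kaledin's Theorem~1.6 records only an equivalence between two resolutions, over an \'etale neighbourhood of a point of $Y$. It is proved by constructing tilting bundles on them which agree in codimension one. The construction depends on an ample line bundle on the first resolution, a large prime $p$ and a residue modulo $p$, and one such choice serves any finite set of projective resolutions.

We apply this at the vertex of $Y$. By Kaledin's Theorem~1.8, the bundle on the first resolution comes from a $\Gm$-equivariant tilting bundle $\cE_1$ on $X_1$. The corresponding reflexive sheaves $\cE_i$ are equivariant and have the same endomorphism algebra. They are locally free and without self-extensions near the vertex, hence everywhere.
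\end{remark}

Theorem~\ref{kaledin} is used only to deduce Theorem~\ref{thmA} from Theorem~\ref{thmB}. We now fix an arbitrary common tilting bundle $\cE$, and we put
\[
\Lambda=\End(\cE)=\End(\cE_i).
\]
This is a finite $R$-algebra. Since $K_{X_i}$ is trivial, Grothendieck duality gives $\RHom_R(\Lambda,R)\cong\Lambda$, so $\Lambda$ is a maximal Cohen--Macaulay $R$-module. If $M,N\in\Db(\Lambda)$ have finite dimensional cohomology, they correspond to complexes on $X_1$ with proper support, and Serre duality gives
\begin{equation}\label{serre}
\Ext^k_\Lambda(M,N)\cong\Ext^{n-k}_\Lambda(N,M)^*.
\end{equation}

The bundles $\cE_i$ and $\cE_j$ are canonically identified on $X_i\cap X_j$. By Proposition~\ref{chartsprop}, on any crepant resolution $X$ they glue to a vector bundle $\cE_X$ with a left action of $\Lambda$. For a closed point $x\in X$ we consider the right $\Lambda$-module
\[
M_x=\Hom(\cE_X,\cO_x)=\cE_X^\vee|_x .
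\]
It depends only on the point $x$, and not on the resolution containing it.

Let $\Lambda^e=\Lambda\otimes_\CC\Lambda^{\mathrm{op}}$, and let $F$ be a resolution of $\Lambda$ by finitely generated free $\Lambda^e$-modules. For two crepant resolutions $X$ and $X'$ we define
\begin{equation}\label{kerneldef}
P_{X,X'}=(\cE_X^\vee\boxtimes\cE_{X'})\otimes_{\Lambda^e}F .
\end{equation}
This is a complex of vector bundles on $X\times X'$, in degrees $\leq0$. It is the kernel of the functor $\RHom(\cE_X,-)\otimes^{\mathrm L}_\Lambda\cE_{X'}$, and its fibre at a closed point $(x,y)$ satisfies
\begin{equation}\label{kernelfibre}
H^{-k}\bigl(P_{X,X'}|_{(x,y)}\bigr)\cong\Ext^k_\Lambda(M_x,M_y)^*.
\end{equation}
We abbreviate $P_{X_i,X_j}$ to $P_{ij}$.

\subsection{The support of the kernels}

\begin{lemma}\label{sheaflemma}
The complex $P_{ij}$ has cohomology only in degree zero, and $\cH^0(P_{ij})$ is a Cohen--Macaulay sheaf of dimension $n$ on $X_i\times_YX_j$.
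\end{lemma}

\begin{proof}
By \eqref{serre}, the groups in \eqref{kernelfibre} vanish unless $0\leq k\leq n$. So $P_{ij}$ is locally quasi-isomorphic to a complex of free modules in degrees $-n,\dots,0$. For $a\in R$, the function $a\otimes1-1\otimes a$ annihilates the $\Lambda^e$-module $\Lambda$, hence the cohomology sheaves of $P_{ij}$. These are therefore sheaves on $X_i\times_YX_j$.

Projective symplectic resolutions are semismall \cite[Lemma~2.11]{Kal06}: over a general point of a subvariety of $Y$ of codimension $c$, the fibres of $X_i$ and $X_j$ have dimension at most $c/2$. So $X_i\times_YX_j$ has codimension at least $n$ in $X_i\times X_j$.

Suppose that $P_{ij}$ has cohomology in negative degrees, and localise at a generic point of the support of that cohomology. We obtain a complex of free modules of length at most $n$, over a regular local ring of dimension at least $n$, whose cohomology in negative degrees is nonzero and has finite length. This contradicts the acyclicity lemma \cite[Lemme~1.8]{PS73}. Finally, $\cH^0(P_{ij})$ has projective dimension at most $n$ and support of codimension at least $n$, so it is Cohen--Macaulay of dimension $n$.
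\end{proof}

Next we deform the algebra $\Lambda$. Let $A=\cO(\cY)$. For $m\geq0$, let $S_m=\CC[t]/(t^{m+1})$ and $\cX_{i,m}=\cX_i\times_{\Aff^1}\Spec S_m$. Since $H^2(X_i,\cEnd\,\cE_i)=0$, the bundle $\cE_i$ lifts to a compatible system of vector bundles $\cE_{i,m}$ on the schemes $\cX_{i,m}$. Since $H^1(X_i,\cEnd\,\cE_i)=0$, there are exact sequences
\[
0\to\Lambda\xrightarrow{\ t^m\ }\End(\cE_{i,m})\to\End(\cE_{i,m-1})\to0 .
\]
So $\End(\cE_{i,m})$ is a finite $A$-algebra, flat over $S_m$, whose reduction modulo $t$ is $\Lambda$.

\begin{lemma}\label{algebralemma}
For all $i$, $j$ and $m$ there is an isomorphism of $A$-algebras $\End(\cE_{i,m})\cong\End(\cE_{j,m})$ which reduces to the identity of $\Lambda$ modulo $t$.
\end{lemma}

\begin{proof}
By Lemma~\ref{modelslemma}(3), there is a closed subset $Z\subset Y$ of codimension at least three such that $Y\setminus Z$ has the same preimage $U$ in $X_i$ and in $X_j$. The sheaf $\cEnd\,\cE_i$ has no higher direct images on $Y$, and $\Lambda$ has depth at least three along $Z$. Hence
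\[
H^0(U,\cEnd\,\cE_i)=H^0(Y\setminus Z,\Lambda)=\Lambda,\qquad
H^1(U,\cEnd\,\cE_i)=H^1(Y\setminus Z,\Lambda)=0 .
\]
By \eqref{compat}, the schemes $\cX_{i,m}$ and $\cX_{j,m}$ induce the same thickening of $U$, as schemes over $\cY$. By the vanishing of $H^1$, the identification $\cE_i|_U=\cE_j|_U$ lifts step by step to an isomorphism $\cE_{i,m}|_U\cong\cE_{j,m}|_U$. By the formula for $H^0$ and induction on $m$, the restriction map $\End(\cE_{i,m})\to\End(\cE_{i,m}|_U)$ is bijective, and the same holds for $j$.
\end{proof}

\begin{proposition}\label{supportprop}
Let $x\in X_i$ and $y\in X_j$ be closed points with $(x,y)\notin\cZ_{ij}$. Then $\Ext^k_\Lambda(M_x,M_y)=0$ for all $k$.
\end{proposition}

\begin{proof}
The open subscheme $(\cX_i\times_\cY\cX_j)\setminus\cZ_{ij}$ has no points with $t\neq0$. We can therefore fix $m$ such that $t^m=0$ on it.

Use Lemma~\ref{algebralemma} to identify $\End(\cE_{i,m})$ and $\End(\cE_{j,m})$ with one $A$-algebra $\Lambda_m$. Let $F_m$ be a resolution of $\Lambda_m$ by finitely generated free modules over $\Lambda_m^e=\Lambda_m\otimes_{S_m}\Lambda_m^{\mathrm{op}}$. Consider the complex of vector bundles
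\[
Q=(\cE_{i,m}^\vee\boxtimes\cE_{j,m})\otimes_{\Lambda_m^e}F_m
\qquad\text{on }\cX_{i,m}\times_{S_m}\cX_{j,m}.
\]
Since $\Lambda_m$ is flat over $S_m$, the reduction of $F_m$ modulo $t$ is a free resolution of $\Lambda$. So the reduction of $Q$ modulo $t$ is quasi-isomorphic to $P_{ij}$, which has cohomology only in degree zero by Lemma~\ref{sheaflemma}. The terms of $Q$ are flat over $S_m$. Filtering by powers of $t$ shows that $Q$ is a resolution of $\cH^0(Q)$, and then the local criterion of flatness shows that $\cH^0(Q)$ is flat over $S_m$.

For $a\in A$, the function $a\otimes1-1\otimes a$ annihilates $\Lambda_m$, hence $\cH^0(Q)$. So $\cH^0(Q)$ is a sheaf on $\cX_i\times_\cY\cX_j$, and outside $\cZ_{ij}$ it is annihilated by $t^m$. A flat $S_m$-module annihilated by $t^m$ is zero. Therefore $\cH^0(Q)$ vanishes at $(x,y)$, and so does $\cH^0(P_{ij})$. We conclude by Lemma~\ref{sheaflemma} and \eqref{kernelfibre}.
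\end{proof}

\subsection{Tilting bundles on arbitrary resolutions}
We can now prove the results stated in the introduction.

\begin{proof}[Proof of Theorem~\ref{thmB}]
A reflexive sheaf as in the statement is the same thing as a common tilting bundle $\cE$, and the corresponding sheaf on a crepant resolution $X$ is the vector bundle $\cE_X$. Since $X$ is proper over $Y$ and $\Lambda$ has finite global dimension, we have functors
\[
\Phi=-\otimes^{\mathrm L}_\Lambda\cE_X\colon\Db(\Lambda)\to\Db(X),\qquad
\Psi=\RHom(\cE_X,-)\colon\Db(X)\to\Db(\Lambda),
\]
and $\Phi$ is left adjoint to $\Psi$. We show that they are inverse equivalences.

\emph{Step 1: $\Psi$ is fully faithful.} The counit $\Phi\Psi\to\mathrm{id}$ is induced by the evaluation morphism of kernels
\[
e_X\colon P_{X,X}\to\cO_\Delta ,
\]
where $\Delta\subset X\times X$ is the diagonal. It is enough to show that $e_X$ is a quasi-isomorphism, and this is a local question on $X\times X$.

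For $X_i$ the counit is an isomorphism on every skyscraper sheaf. So the cone of $e_{X_i}$ has zero derived restriction to every $\{x\}\times X_i$, and hence it is zero. On $(X\cap X_i)\times(X\cap X_i)$ the morphisms $e_X$ and $e_{X_i}$ coincide. By Proposition~\ref{chartsprop}, these open sets cover $\Delta$.

Now let $x\neq y$ be closed points of $X$, and choose $i$ and $j$ with $x\in X_i$ and $y\in X_j$. By Corollary~\ref{sepcor}, $(x,y)\notin\cZ_{ij}$. By Proposition~\ref{supportprop} and \eqref{kernelfibre}, the complex $P_{X,X}$ is acyclic at $(x,y)$. So $e_X$ is a quasi-isomorphism off the diagonal too.

\emph{Step 2: $\Phi(M_z)\neq0$ for every closed point $z\in X_1$.} By \eqref{kernelfibre}, the closed points of the support of $\cH^0(P_{X_1,X})$ are the pairs $(z,x)$ with $\Hom_\Lambda(M_z,M_x)\neq0$. This support is closed and contains the diagonal of $X_1\cap X$. The closure of that diagonal surjects onto $X_1$, because $X$ is proper over $Y$. So for every $z$ there is a closed point $x\in X$ with
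\[
\Hom(\Phi(M_z),\cO_x)=\Hom_\Lambda(M_z,M_x)\neq0 .
\]

\emph{Step 3: each $M_z$ lies in the image of $\Psi$.} We use the standard Calabi--Yau splitting argument, as in \cite{Bri99}. Complete the unit to a triangle
\[
N_z\to M_z\to\Psi\Phi(M_z)\xrightarrow{\ \delta\ }N_z[1].
\]
All these objects have finite dimensional cohomology, since the functors are $R$-linear. By Step~1, $\Phi(N_z)=0$, so $\Ext^k_\Lambda(N_z,\Psi\Phi(M_z))=0$ for all $k$. By \eqref{serre}, $\delta=0$, and $M_z\cong N_z\oplus\Psi\Phi(M_z)$. The second summand is nonzero by Steps~1 and~2. Since $\End_\Lambda(M_z)=\End(\cO_z)=\CC$, we get $N_z=0$.

\emph{Step 4: conclusion.} Let $M\in\Db(\Lambda)$, and let $N$ be the cone of the unit $M\to\Psi\Phi(M)$. Then $\Phi(N)=0$. By Step~3, $\Ext^k_\Lambda(N,M_z)=0$ for all $k$ and all closed points $z\in X_1$. Under the equivalence $\Db(\Lambda)\simeq\Db(X_1)$, the modules $M_z$ correspond to the skyscraper sheaves, so $N=0$. Thus $\Phi$ and $\Psi$ are inverse equivalences. Taking $M=\Lambda$ gives $\RHom(\cE_X,\cE_X)=\Lambda$, so $\cE_X$ is a tilting bundle with endomorphism algebra $\Lambda$.
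\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
By Corollary~\ref{smoothcor} and Theorem~\ref{kaledin}, there is a common tilting bundle $\cE$. Let $\Lambda=\End(\cE)$. We have just shown that $\cE_X$ is a tilting bundle with endomorphism algebra $\Lambda$, for every crepant resolution $X$. Hence
\[
\RHom(\cE_X,-)\otimes^{\mathrm L}_\Lambda\cE_{X'}\colon\Db(X)\to\Db(X')
\]
is an equivalence, and it is $Y$-linear by the projection formula. Its kernel $P_{X,X'}$ coincides with $P_{ij}$ on $(X\cap X_i)\times(X'\cap X_j)$. By Lemma~\ref{sheaflemma}, it is a Cohen--Macaulay sheaf on $X\times_YX'$.
\end{proof}

\subsection{Consequences and examples}
First, the derived McKay correspondence for symplectic groups needs no projectivity hypothesis.

\begin{corollary}
Let $G\subset\mathrm{Sp}(V)$ be a finite group, and let $X$ be any crepant resolution of $V/G$. Then $\Db(X)\simeq\Db([V/G])$.
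\end{corollary}

\begin{proof}
The quotient $V/G$ is a conical symplectic variety \cite{Bea00}. By Corollary~\ref{smoothcor} it has a projective crepant resolution, for which the statement is \cite[Theorem~1.1]{BK04}. Now apply Theorem~\ref{thmA}.
\end{proof}

Second, Bridgeland stability conditions exist even when there is no ample class from which to build them.

\begin{corollary}
Let $X$ be any crepant resolution of a conical symplectic variety $Y$. The subcategory of $\Db(X)$ of objects supported over the vertex of $Y$ has a Bridgeland stability condition.
\end{corollary}

\begin{proof}
By Theorem~\ref{thmA}, this subcategory has a bounded $t$-structure whose heart consists of the finite dimensional $\Lambda$-modules supported at the vertex. This heart has finite length and finitely many simple objects. Any choice of central charges for them in the upper half plane defines a stability condition \cite[Proposition~5.3]{Bri07}.
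\end{proof}

\begin{example}
Let $Y$ be the affine quiver variety of the five-pointed star, with dimension one at every vertex and a one-dimensional framing at each outer vertex. Kaplan and Schedler \cite{KS25} construct a crepant resolution $X$ of $Y$ which cannot be obtained by iterating locally projective crepant partial resolutions. By Theorem~\ref{thmA}, $X$ has a tilting bundle and is derived equivalent to the smooth Nakajima quiver varieties resolving $Y$.
\end{example}

The last example shows why the deformation of Section~3 is needed.

\begin{example}\label{mukaiex}
Let $Y$ be the cone of nilpotent $3\times3$ matrices of rank at most one. Its projective crepant resolutions are $X_1=T^*\PP^2$ and $X_2=T^*\check{\PP}^2$, and $\cO\oplus\cO(1)\oplus\cO(2)$ is a common tilting bundle. Take a point $x\in\PP^2$ and a line $y\in\check{\PP}^2$ not passing through it. The pair $(x,y)$ is not in the closure of the graph of the Mukai flop $X_1\dashrightarrow X_2$. However, $M_x$ and $M_y$ are uniserial modules with the same three composition factors in opposite orders, so $\Hom_\Lambda(M_x,M_y)\neq0$.

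Here $\cX_1\dashrightarrow\cX_2$ is the standard flop of a plane in a fivefold, and $\cZ_{12}$ contains all of $\PP^2\times\check{\PP}^2$. So it is the limit of the graphs, rather than the graph of $X_1\dashrightarrow X_2$, which contains all the non-orthogonal pairs.
\end{example}

\begin{thebibliography}{BCHM10}

\bibitem[ADHL15]{ADHL15}
I.~Arzhantsev, U.~Derenthal, J.~Hausen and A.~Laface, \emph{Cox rings}, Cambridge Studies in Advanced Mathematics 144, Cambridge University Press, 2015.

\bibitem[AP16]{AP16}
M.~Arbo and N.~Proudfoot, \emph{Hypertoric varieties and zonotopal tilings}, Int. Math. Res. Not. (2016), no.~23, 7268--7301.

\bibitem[BCHM10]{BCHM10}
C.~Birkar, P.~Cascini, C.~Hacon and J.~McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. 23 (2010), 405--468.

\bibitem[Bea00]{Bea00}
A.~Beauville, \emph{Symplectic singularities}, Invent. Math. 139 (2000), 541--549.

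\bibitem[BK04]{BK04}
R.~Bezrukavnikov and D.~Kaledin, \emph{McKay equivalence for symplectic resolutions of quotient singularities}, Proc. Steklov Inst. Math. 246 (2004), 13--33.

\bibitem[BO02]{BO02}
A.~Bondal and D.~Orlov, \emph{Derived categories of coherent sheaves}, Proceedings of the ICM (Beijing, 2002), Vol.~II, 47--56.

\bibitem[BR12]{BR12}
R.~Bezrukavnikov and S.~Riche, \emph{Affine braid group actions on derived categories of Springer resolutions}, Ann. Sci. \'Ec. Norm. Sup\'er. 45 (2012), 535--599.

\bibitem[Bri99]{Bri99}
T.~Bridgeland, \emph{Equivalences of triangulated categories and Fourier--Mukai transforms}, Bull. London Math. Soc. 31 (1999), 25--34.

\bibitem[Bri07]{Bri07}
T.~Bridgeland, \emph{Stability conditions on triangulated categories}, Ann. of Math. 166 (2007), 317--345.

\bibitem[dFH11]{dFH11}
T.~de~Fernex and C.~Hacon, \emph{Deformations of canonical pairs and Fano varieties}, J. Reine Angew. Math. 651 (2011), 97--126.

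\bibitem[FPV26]{FPV26}
M.~Fava, N.~Pagani and F.~Viviani, \emph{A complete classification of modular compactifications of the universal Jacobian}, arXiv:2603.05455.

\bibitem[Hub24]{Hub24}
A.~Hubbard, \emph{All crepant resolutions of hyperpolygon spaces via their Cox rings}, preprint, 2024.

\bibitem[Huy99]{Huy99}
D.~Huybrechts, \emph{Compact hyperk\"ahler manifolds: basic results}, Invent. Math. 135 (1999), 63--113.

\bibitem[Kal06]{Kal06}
D.~Kaledin, \emph{Symplectic singularities from the Poisson point of view}, J. Reine Angew. Math. 600 (2006), 135--156.

\bibitem[Kal08]{Kal08}
D.~Kaledin, \emph{Derived equivalences by quantization}, Geom. Funct. Anal. 17 (2008), 1968--2004; arXiv:math/0504584.

\bibitem[Kal09]{Kal09}
D.~Kaledin, \emph{Geometry and topology of symplectic resolutions}, Algebraic Geometry (Seattle, 2005), Proc. Sympos. Pure Math. 80, Part~2, 2009; arXiv:math/0608143.

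\bibitem[Kaw02]{Kaw02}
Y.~Kawamata, \emph{$D$-equivalence and $K$-equivalence}, J. Differential Geom. 61 (2002), 147--171.

\bibitem[KM98]{KM98}
J.~Koll\'ar and S.~Mori, \emph{Birational geometry of algebraic varieties}, Cambridge Tracts in Mathematics 134, Cambridge University Press, 1998.

\bibitem[KS25]{KS25}
D.~Kaplan and T.~Schedler, \emph{Nonprojective crepant resolutions of quiver varieties}, arXiv:2505.08624.

\bibitem[Log08]{Log08}
T.~Logvinenko, \emph{Derived McKay correspondence via pure-sheaf transforms}, Math. Ann. 341 (2008), 137--167.

\bibitem[Los21]{Los21}
I.~Losev, \emph{Localization theorems for quantized symplectic resolutions}, arXiv:2103.11193.

\bibitem[Nam08]{Nam08}
Y.~Namikawa, \emph{Flops and Poisson deformations of symplectic varieties}, Publ. Res. Inst. Math. Sci. 44 (2008), 259--314.

\bibitem[Nam11]{Nam11}
Y.~Namikawa, \emph{Poisson deformations of affine symplectic varieties}, Duke Math. J. 156 (2011), 51--85.

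\bibitem[Nam15]{Nam15}
Y.~Namikawa, \emph{Poisson deformations and birational geometry}, J. Math. Sci. Univ. Tokyo 22 (2015), 339--359.

\bibitem[PS73]{PS73}
C.~Peskine and L.~Szpiro, \emph{Dimension projective finie et cohomologie locale}, Publ. Math. IH\'ES 42 (1973), 47--119.

\bibitem[\v{S}VdB20]{SVdB20}
\v{S}.~\v{S}penko and M.~Van~den~Bergh, \emph{Non-commutative crepant resolutions for some toric singularities II}, J. Noncommut. Geom. 14 (2020), 73--103; arXiv:1707.08245.

\bibitem[VdB22]{VdB22}
M.~Van~den~Bergh, \emph{Non-commutative crepant resolutions, an overview}, Proceedings of the ICM 2022; arXiv:2207.09703.

\end{thebibliography}

\end{document}
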